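\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{crit}[equation]{Criterion}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\numberwithin{equation}{section}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\GSp}{\operatorname{GSp}}
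\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\lr}[1]{\langle{#1}\rangle}

\begin{document}
\title{Rigid Hyperelliptic Jacobians of Squarefree Conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g \ge 3$, we construct infinitely many $g$-dimensional abelian varieties $A_{/\Q}$, with squarefree conductor $N$ and geometric endomorphism ring $\Z$, which are determined up to isogeny by $N$ and $A[4]$. More precisely, an abelian variety $B$ of conductor dividing $N^d$ with $B[4] \simeq A[4]^d$ is isogenous to $A^d$. For the same $A$, we prove that the $2$-adic adjoint Selmer group vanishes, as conjectured by Bloch and Kato. These varieties are Zariski dense in the hyperelliptic locus. The proof is unconditional and uses no automorphic forms.
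\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{Intro}

For a few small squarefree $N$, Schoof \cite{Sch1,Sch2} found all semistable abelian varieties over $\Q$ with good reduction outside $N$. His method depends on discriminant bounds, which soon give out. Brumer and Kramer reached large conductors by prescribing the torsion. They asked when an abelian variety is determined up to isogeny by its conductor and its $p$-torsion, and they gave a sufficient condition for certain surfaces \cite{BK1} and threefolds \cite{BK2} of prime conductor. For threefolds, the condition concerns a ray class group in a field of degree 21. It was verified by machine for several thousand Jacobians, which led them to suggest that it might hold infinitely often.

Their condition forces a group of extensions of $A[2]$ by itself to vanish. The counterpart in characteristic 0 is a case of the Bloch--Kato conjecture \cite{BlK}, namely $H^1_f(\Q,\End V_pA) = 0$. Results of this kind are known for elliptic curves, beginning with \cite{Fl}, for some abelian surfaces \cite{CG} and for many regular algebraic automorphic representations \cite{NT,AHTW}. Those proofs use automorphic forms and do not reach a generic abelian variety of dimension 3 or more. Dogra \cite{Do} and Berry \cite{Be} bound the Selmer group of $\wedge^2 V_2A$ for individual hyperelliptic Jacobians by a 2-descent, again by machine. Here we settle both questions for infinitely many abelian varieties of each dimension $g \ge 3$, in the following form.

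\begin{Def} \label{RigidDef}
Let $A_{/\Q}$ have dimension $g$ and odd squarefree conductor $N$. Let $\rho$ be the Galois representation on $T = T_2A$ and let $V = T \otimes \Q_2$. We say that $A$ is {\em rigid} if it has all of the following properties.
\begin{enumerate}[{\rm i)}]
\item For every $d \ge 1$, an abelian variety $B_{/\Q}$ of conductor dividing $N^d$, with $B[4] \simeq A[4]^d$ as Galois modules, is isogenous to $A^d$. \vspace{2 pt}
\item A continuous representation $\Gal(\ov{\Q}/\Q) \to \GL_{2g}(\Z_2)$ which is congruent to $\rho$ modulo 4, is crystalline at 2 with Hodge--Tate weights 0 and 1, and has conductor $N$ away from 2, is isomorphic to $\rho$. \vspace{2 pt}
\item $H^1_f(\Q,\End V) = 0$.
\end{enumerate}
\end{Def}

\begin{theo} \label{MainThm}
Let $g \ge 3$. Consider the hyperelliptic curves $C_{/\Q}$ of genus $g$ whose Jacobian $A$ is rigid and has $2$-adic Galois image open in $\GSp_{2g}(\Z_2)$. They are Zariski dense in the moduli space of hyperelliptic curves. The number of integers up to $H$ which are conductors of such $A$ is $\gg_g H^{2/(2g+1)} (\log H)^{-2g-1}$.
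\end{theo}

\begin{cor} \label{MainCor}
For $C$ and $A$ as in the theorem, $H^1_f(\Q, H^2(Y_{\ov{\Q}},\Q_2(1))) = 0$ whenever $Y$ is a power of $C$ or of $A$. Moreover, as Bloch and Kato predict,
$$
\dim H^1_f(\Q,\Sym^2 V) = \tfrac{1}{2}g(g-1) \quad \text{and} \quad \dim H^1_f(\Q,\wedge^2 V) = \tfrac{1}{2}g(g+1)-1.
$$
\end{cor}

Since the image is open, $\End A_{\ov{\Q}} = \Z$. Property (ii) gives the Fontaine--Mazur conjecture for the minimally ramified Barsotti--Tate lifts of $A[4]$ to $\Z_2$. To our knowledge, none of the three properties was previously known for infinitely many geometrically distinct abelian varieties of a given dimension $g \ge 3$ with $\End A_{\ov{\Q}} = \Z$.

Our Jacobians have rational 2-torsion, so $A[4]$ takes over the role played by $A[2]$ in \cite{BK1,BK2}, and their conductors are composite. We do not prove that infinitely many threefolds of prime conductor satisfy the condition of \cite{BK2}, and we say nothing about $V_pA$ for odd $p$.

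Descent in a pencil whose discriminant has prime-valued factors goes back to Swinnerton-Dyer and \cite{CSS}. The theorem of Green, Tao and Ziegler replaces Schinzel's hypothesis in \cite{HSW}, and Koymans and Pagano \cite{KP} combined it with 2-descent. Closest to our method is the work of Koymans and Morgan \cite{KM} on Mordell--Weil ranks of quadratic twists, where the linear forms of \S \ref{Pencils} already occur. Twisting does not change $\End V$, so we move a branch point instead. Averaging a Selmer group over Legendre symbols is an idea of Heath-Brown \cite{HB} and Swinnerton-Dyer \cite{SD}.

\section{Overview} \label{Overview}

Throughout, $g \ge 3$. When $A[2]$ is rational, $\rho \equiv 1+2\theta \pmod{4}$ for a homomorphism $\theta$ with values in $\End A[2]$. In \S \ref{Selmer}, we define two Selmer groups over $\F_2$ which depend only on $\theta$, one for $\Sym^2 V$ and one for $\wedge^2 V$. Each contains certain {\em inner} classes, and $A$ is rigid if there are no others. The linear algebra needed to bound these groups is in \S \ref{Linear}.

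In \S \ref{Pencils}, we consider the curves
$$
Y^2 = (n-mX)(X-a_1) \cdots (X-a_{2g+1}),
$$
with the $a_k$ fixed. We arrange that each $n-a_km$ is the product of many auxiliary primes, chosen in advance, and one further prime. The Legendre symbols among the auxiliary primes are at our disposal. Those among the further primes all equal one sign, which we cannot control.

In \S \ref{Rigid}, we choose the first set of symbols at random and compute a first moment. The equations for the two Selmer groups outnumber the unknowns by $\frac{1}{2}g(g-1)$ and $\frac{1}{2}g(g+1)-1$, respectively. For $g \ge 3$, this surplus is enough to remove all non-inner classes from both groups, whatever the uncontrolled sign may be.

Let $G = \Gal(\ov{\Q}/\Q)$, with decomposition groups $G_\ell$ and complex conjugation $c$. The 2-adic cyclotomic character $\chi$ has Hodge--Tate weight 1. Write $\chi_a\!: G \to \F_2$ for the additive character of $\Q(\sqrt{a})$. For odd $p$, let $\varphi_p$ be any Frobenius element of $G_p$ and let $\tau_p$ generate the maximal pro-2 quotient of inertia. At 2, fix $\sigma$ in the inertia group with $\chi(\sigma) = -1$, and a Frobenius $\varphi_2$ which fixes $\sqrt{-1}$.

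\subsection*{Tensors}

Let $E$ be a symplectic space of dimension $2g$ over $\F_2$. View $u \otimes v$ as the endomorphism $z \mapsto \lr{v,z}u$. Its adjoint is $(u \otimes v)^\dagger = v \otimes u$ and its trace is $\lr{u,v}$. Put $t_v = v \otimes v$ and $u \wedge v = u \otimes v + v \otimes u$. Define subspaces $\fh \supset \fs \supset \fa \supset \fa_0$ of $\End E$ by
\begin{align*}
\fh &= \{ y \mid y+y^\dagger \text{ is a scalar } \nu(y) \}, & \fs &= \{ y \mid y = y^\dagger \}, \\
\fa &= \{ y+y^\dagger \mid y \in \End E \}, & \fa_0 &= \{ y+y^\dagger \mid \tr y = 0 \}.
\end{align*}
Then $\dim \fs = 2g^2+g = \dim \fh-1$ and $\dim \fa = 2g^2-g = \dim \fa_0+1$. The $t_v$ span $\fs$, and $u \wedge v$ lies in $\fa_0$ exactly when $\lr{u,v} = 0$. For $y$ in $\fh$, the function $z \mapsto \lr{yz,z}$ is linear exactly when $y \in \fs$, and is zero exactly when $y \in \fa$. In particular, $1 \in \fa$. We have $[y,F]^\dagger = [y^\dagger,F]$ for $F \in \fh$ and $y \in \End E$.

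The letter $\fg$ always stands for $\fs$ or $\fa_0$. Set $h = \frac{1}{2}g(g+1)$ in the first case and $h = \frac{1}{2}g(g-1)$ in the second. The surplus mentioned above is $\Delta(\fg) = \dim \fg - 3h$, so
\begin{equation} \label{surplus}
\Delta(\fs) = \tfrac{1}{2}g(g-1) \ge 3 \quad \text{and} \quad \Delta(\fa_0) = \tfrac{1}{2}g(g+1)-1 \ge 5.
\end{equation}
Let $e \in \fh$ be an idempotent with $\nu(e) = 1$. Its image $E_1$ and kernel $E_0$ are Lagrangian. The solutions of $[e,\eta] = \eta$ form $E_1^{\otimes 2} \oplus E_0^{\otimes 2}$, while $\eta \mapsto (1+e)\eta e$ is the projection to $E_0^{\otimes 2}$. Hence
\begin{equation} \label{idem}
\dim \{ \eta \in \fg \mid [e,\eta] = \eta \} = 2h \quad \text{and} \quad \dim \, (1+e) \fg e = h.
\end{equation}

\section{Two Selmer groups} \label{Selmer}

In this section, $A_{/\Q}$ is principally polarized, its conductor $N$ is odd and squarefree, and $G$ acts trivially on $E = A[2]$. Write $\rho = 1+2\Theta$ and let $\theta$ be the reduction of $\Theta$ modulo 2. By the Weil pairing, $\theta$ is a homomorphism $G \to \fh$ and $\nu \circ \theta = \chi_{-1}$. We assume, for each $p \mid N$, that $\theta(\tau_p) = t_v$ for some $v \ne 0$ depending on $p$. The symbols $\Theta'$ and $\theta'$ have the same meaning for any representation $\rho'$ which is trivial modulo 2.

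\begin{Def}
A continuous representation $\rho' = 1+2\Theta'$ of $G$ on a finite free $\Z_2$-module, trivial modulo 2, is {\em admissible of degree} $d$ if it is unramified outside $2N\infty$, is crystalline at 2 with weights in $\{0,1\}$, and satisfies $\Theta'(\tau_p)^2 = 0$ and $\rk \Theta'(\tau_p) \le d$ for all $p \mid N$.
\end{Def}

Thus $\rho$ is admissible of degree 1.

\begin{lem} \label{LocalShape}
Let $\rho'$ be admissible of degree $d$.
\begin{enumerate}[{\rm i)}]
\item Both $\theta'(c)$ and $e' = \theta'(\sigma)$ are idempotent and $(1+e')\theta'(\varphi_2)e' = 0$. On the inertia group at $2$, we have $\det \rho' = \chi^{\rk e'}$. \vspace{2 pt}
\item The restriction of $\theta'$ to $G_2$ is $\chi_{-1}\theta'(\sigma) + \chi_5 \theta'(\varphi_2)$. \vspace{2 pt}
\item If $p \mid N$ and $\rk \theta'(\tau_p) = d$, then the image and kernel of $\theta'(\tau_p)$ are the reductions of those of $\Theta'(\tau_p)$ and are stable under $\theta'(\varphi_p)$.
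\end{enumerate}
\end{lem}

\begin{proof}
From $\rho'(c)^2 = 1$, we get $\Theta'(c)^2 = -\Theta'(c)$. By \cite[Cor.\! 2.2.6]{Ki}, a crystalline representation with weights in $\{0,1\}$ comes from a 2-divisible group. After an isogeny, $\rho'$ is therefore the Tate module of a 2-divisible group $\cG$ over $\Z_2$. As the Galois action on $\cG[2]$ is trivial, $\cG[2]$ is filtered by group schemes of order 2. These are \'{e}tale or multiplicative \cite{TO}, so $\cG^0$ is multiplicative. Inertia acts by $\chi$ on $T_2\cG^0$ and trivially on the quotient. Hence $-\Theta'(\sigma)$ is a projector onto the saturated $G_2$-submodule $T_2\cG^0$, and (i) follows.

Over $W(\ov{\F}_2)$, Kummer theory describes the extension $\cG[4]$ by a matrix of units. Their square roots generate the field of points of $\cG[2]$, so they are squares. The field of points of $\cG[4]$ is thus generated by square roots of units. Hence $\chi_2$ does not occur in $\theta'|_{G_2}$, which is (ii).

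In (iii), the ranks of $\Theta'(\tau_p)$ and $\theta'(\tau_p)$ agree, so the image of $\Theta'(\tau_p)$ is saturated, as is its kernel. Both are stable under $\rho'(\varphi_p)$, and therefore under $\Theta'(\varphi_p)$.
\end{proof}

We consider the following linear conditions on a continuous homomorphism $\xi\!: G \to \End E$. In the last two, $p$ runs over the primes dividing $N$ and $\varphi_p$ over the Frobenius elements. There we write $\theta(\tau_p) = t_v$ and $F = \theta(\varphi_p)$, so that $Fv = \lambda v$ for some $\lambda \in \F_2$, by the lemma.
\begin{enumerate}[{\bf \hspace{3 pt} S1.}]
\item $\xi$ is unramified outside $2N\infty$. \vspace{2 pt}
\item $[\theta(c),\xi(c)] = \xi(c)$. \vspace{2 pt}
\item $\xi|_{G_2} = \chi_{-1}\xi(\sigma) + \chi_5\xi(\varphi_2)$. With $e = \theta(\sigma)$, we have $[e,\xi(\sigma)] = \xi(\sigma)$ and
$$
(1+e)\xi(\varphi_2)e = \xi(\sigma)\theta(\varphi_2)e + (1+e)\theta(\varphi_2)\xi(\sigma).
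$$
\item $\xi(\tau_p) = u \otimes v + v \otimes u'$, with $\lr{u+u',v} = 0$, and
$$
\xi(\varphi_p)v \equiv (F+\lambda)u, \qquad \xi(\varphi_p)^\dagger v \equiv (F+\lambda)u' \pmod{v}.
$$
\item $\xi(\varphi_p)v = (F+\lambda)u$, with $u$ as in {\bf S4}.
\end{enumerate}
Conditions {\bf S1}--{\bf S4} are preserved by $\xi \mapsto \xi^\dagger$, because $e^\dagger = 1+e$ and $\theta(\varphi_2) \in \fs$. By {\bf S1} and {\bf S3},
\begin{equation} \label{expand}
\xi = \chi_{-1} \, \xi(c) + \sum_{p \mid N} \chi_p \, \xi(\tau_p).
\end{equation}
Hence {\bf S1}--{\bf S4} imply that $\tr \xi = 0$, and that $\xi = 0$ if its values are scalars.

\begin{lem} \label{Blocks}
Let $\rho'$ be admissible of degree $2d$, with $\theta' = \left[\begin{smallmatrix} \theta^{\oplus d} & \xi \\ 0 & \theta^{\oplus d} \end{smallmatrix}\right]$. Then each of the $d^2$ blocks of $\xi$ satisfies {\bf S1}--{\bf S4}. It also satisfies {\bf S5} if, for every $p \mid N$, Frobenius acts as a scalar on the image of $\Theta'(\tau_p)$.
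\end{lem}

\begin{proof}
Regard $\theta'$ as $\theta^{\oplus d} + \epsilon \xi$, with $\epsilon^2 = 0$. Then {\bf S1} is clear, while {\bf S2} and {\bf S3} are the coefficients of $\epsilon$ in Lemma \ref{LocalShape}(i),(ii).

Let $t = t_v^{\oplus d}$. The $\F_2$-rank of $t+\epsilon\xi(\tau_p)$ is at least $2d$, with equality only if $\xi(\tau_p)$ carries the kernel of $t$ into its image. So each block has the form $u \otimes v + v \otimes u'$, and $\theta'(\tau_p)^2 = 0$ gives $\lr{u+u',v} = 0$. The image of $\theta'(\tau_p)$ is that of ${\bf v} + \epsilon {\bf u}\!: \F_2[\epsilon]^d \to E[\epsilon]^d$, where ${\bf v} = v^{\oplus d}$ and ${\bf u}$ is the matrix of the vectors $u$. By Lemma \ref{LocalShape}(iii), there is a matrix $\Lambda \in M_d(\F_2)$ such that
$$
(F+\epsilon\xi(\varphi_p))({\bf v}+\epsilon {\bf u}) = ({\bf v}+\epsilon {\bf u})(\lambda+\epsilon\Lambda).
$$
Thus $\xi(\varphi_p){\bf v} = (F+\lambda){\bf u} + {\bf v}\Lambda$. This is the first congruence of {\bf S4}, and $\Lambda = 0$ if Frobenius acts as a scalar. Stability of the kernel gives the same statement for the adjoints. That is the second congruence, since $F^\dagger$ and $F$ differ by a scalar.
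\end{proof}

\begin{cor} \label{Difference}
Let $\rho_1$ and $\rho_2$ be admissible of degree $d$ and congruent to $\rho^{\oplus d}$ modulo $4$. If $\rho_1-\rho_2 = 2^k\Xi$, with $k \ge 2$ and $\Xi$ integral, then the blocks of $\Xi \bmod 2$ satisfy {\bf S1}--{\bf S4}. They satisfy {\bf S5} if each $\varphi_p$ acts by one and the same scalar on the images of $\rho_1(\tau_p)-1$ and $\rho_2(\tau_p)-1$.
\end{cor}

\begin{proof}
Apply the lemma to $\left[\begin{smallmatrix} \rho_1 & 2\Xi \\ 0 & \rho_2 \end{smallmatrix}\right]$, which is conjugate to $\rho_1 \oplus \rho_2$ over $\Q_2$.
\end{proof}

If $\tilde{y}$ lifts $y$ and $k \ge 2$, then
\begin{equation} \label{conj}
(1+2^{k-1}\tilde{y}) \, \rho' \, (1+2^{k-1}\tilde{y})^{-1} \equiv \rho' + 2^k[y,\theta'] \pmod{2^{k+1}}.
\end{equation}
By the corollary, $[y,\theta]$ therefore satisfies {\bf S1}--{\bf S5} for every $y \in \End E$.

\begin{Def}
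Let $\Sel(\fs)$ consist of the $\xi\!: G \to \fs$ satisfying {\bf S1}--{\bf S5}, and let $\Sel(\fa_0)$ consist of the $\xi\!: G \to \fa_0$ satisfying {\bf S1}--{\bf S4}. Their subgroups of {\em inner} classes are
$$
\Inn(\fs) = \{ [y,\theta] \mid y \in \fh \} \quad \text{and} \quad \Inn(\fa_0) = \{ [y,\theta] \mid y \in \fa \}.
$$
\end{Def}

\begin{crit} \label{Crit}
If $\Sel(\fg) = \Inn(\fg)$ for $\fg = \fs$ and $\fg = \fa_0$, then $A$ is rigid.
\end{crit}

\begin{proof}
First, every $\xi$ satisfying {\bf S1}--{\bf S5} has the form $[y,\theta]$ with $y \in \End E$. Indeed, $\tr \xi = 0$, so $\xi+\xi^\dagger$ lies in $\Sel(\fa_0)$ and equals $[y+y^\dagger,\theta]$ for some $y$. Then $\xi+[y,\theta]$ takes values in $\fs$, so it lies in $\Sel(\fs)$ and is inner.

\vspace{3 pt}
\noindent {\bf Claim}. {\em Let $\rho' \equiv \rho^{\oplus d} \pmod{4}$ be admissible of degree $d$. Suppose that $p^{-1}\rho'(\varphi_p)$ has finite order on the image of $\Theta'(\tau_p)$ for each $p \mid N$. Then $\rho' \simeq \rho^{\oplus d}$.}
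\vspace{3 pt}

By Lemma \ref{LocalShape}(iii), this automorphism of finite order is congruent to $p^{-1}(1+2\lambda)$ modulo 4. By Minkowski's lemma, it is the scalar $\pm 1$ in that class. The same holds for $\rho^{\oplus d}$. If $\rho' = \rho^{\oplus d} + 2^k\Xi$ with $k \ge 2$, Corollary \ref{Difference} now shows that $\Xi \equiv [y,\theta^{\oplus d}] \pmod{2}$ for some $y$. Conjugation as in \eqref{conj} raises $k$ by 1, and passing to the limit proves the Claim.

We check the three parts of Definition \ref{RigidDef}. In the first two, let $\rho'$ be the representation in question. Its image is a pro-2 group, so its conductor exponent at $p$ is $\rk \Theta'(\tau_p)$. An eigenvalue $\mu$ of $\rho'(\tau_p)$ is a root of unity, by the monodromy theorem. Since $\theta'(\tau_p)$ is nilpotent, $(\mu-1)/2$ has positive valuation, so $\mu = 1$. Thus $\rho'(\tau_p)$ is unipotent.

\vspace{2 pt}
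i) By \cite{Gr}, $B$ is semistable, $\Theta'(\tau_p)^2 = 0$ and the image of $\Theta'(\tau_p)$ lies in the toric part of $T_2B$. There Frobenius acts as $p$ times an automorphism of finite order. The Claim gives $T_2B \simeq T^d$, so $B$ is isogenous to $A^d$ by Faltings \cite{Fa}.

\vspace{2 pt}
ii) Here $\Theta'(\tau_p)$ is nilpotent of rank 1, so $\rho'$ is admissible of degree 1. By Lemma \ref{LocalShape}(i), $\chi^{-g}\det \rho'$ is unramified at all primes, hence trivial. Suppose that $J$ is a perfect alternating form on $T$, congruent to the Weil pairing modulo 2, which $\rho'$ multiplies by $\chi$ modulo $2^k$. The Weil pairing itself will do for $k = 2$. Let $*$ denote the adjoint for $J$. Then $\rho'' = \chi \cdot (\rho'^*)^{-1}$ is admissible of degree 1 and
$$
\rho''^{-1}\rho' = \chi^{-1}\rho'^*\rho' = 1+2^k\Xi, \quad \text{with } \Xi^* = \Xi.
$$
Since $J(\Xi \, \cdot, \cdot)$ is alternating, each value of $\Xi$ is $Y+Y^*$ with $Y$ integral. Taking determinants gives $2\tr Y \equiv 0 \pmod{4}$, so $\xi = \Xi \bmod 2$ takes values in $\fa_0$. By Corollary \ref{Difference}, $\xi$ lies in $\Sel(\fa_0)$, so $\xi = [y,\theta]$ with $y \in \fa$. Choose a lift with $\tilde{y}^* = \tilde{y}$ and replace $J$ by $J((1+2^{k-1}\tilde{y}) \, \cdot,\cdot)$. This conjugates $\rho''$ and raises $k$ by 1, by \eqref{conj}. In the limit, $\rho'$ is symplectic with multiplier $\chi$.

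Now $\Theta'(\tau_p)$ is a unit multiple of $\tilde{v} \otimes \tilde{v}$, where $\rho'(\varphi_p)\tilde{v} = \alpha\tilde{v}$. The relation $\varphi_p\tau_p\varphi_p^{-1} = \tau_p^p$ gives $\alpha^2/p = p$. Hence $\alpha = \pm p$ and the Claim applies.

\vspace{2 pt}
iii) Write $\End V = \Q_2 \oplus W_{\fs} \oplus W_{\fa_0}$, where $W_{\fs}$ is the skew-adjoint part for the Weil pairing and $W_{\fa_0}$ is the traceless self-adjoint part. Class field theory gives $H^1_f(\Q,\Q_2) = 0$. Let $Z$ be the finitely generated $\Z_2$-module of continuous cocycles $\Xi\!: G \to W_\fg \cap \End T$ whose class lies in $H^1_f(\Q,W_\fg)$. Reduction embeds $Z/2Z$ in $\Hom(G,\fg)$.

For $\Xi \in Z$, the representation $\rho' = (1+2\epsilon\Xi)\rho$ on $T[\epsilon]$ is crystalline at 2 and splits over $\Q_2$ on each odd inertia group. So it is admissible of degree 2, and $\Xi \bmod 2$ satisfies {\bf S1}--{\bf S4} by Lemma \ref{Blocks}. If $\fg = \fs$, then $\rho'$ is symplectic over $\Z_2[\epsilon]$ with multiplier $\chi$. As in (ii), we get $\alpha^2 = p^2$ in $\Q_2[\epsilon]$, so $\alpha = \pm p$ and {\bf S5} holds too. Thus $Z/2Z \subseteq \Sel(\fg) = \Inn(\fg)$.

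An element $y$ of $\fh = \fs + \F_2\theta(c)$, or of $\fa$, has an integral lift $\tilde{y}$ in $\Q_2 \oplus W_{\fs}$, or in $\Q_2 \oplus W_{\fa_0}$, respectively. Then $\frac{1}{2}(\rho\tilde{y}\rho^{-1}-\tilde{y})$ is an element of $Z$ which reduces to $[y,\theta]$ and is a coboundary in $W_\fg$. By Nakayama's lemma, such elements generate $Z$. Hence $H^1_f(\Q,W_\fg) = 0$.
\end{proof}

It is convenient to put the conditions at $p$ for both groups in one form.

\begin{Not} \label{MP}
For $v \ne 0$ in $E$, set
$$
\begin{array}{l l l}
M_v = \{ u \wedge v + st_v \mid u \in E, \, s \in \F_2 \}, & P_v = E & \text{if } \fg = \fs, \vspace{2 pt} \\
M_v = \{ u \wedge v \mid u \in v^\perp \}, & P_v = v^\perp/\F_2v & \text{if } \fg = \fa_0.
\end{array}
$$
Let $\pi_v\!: \fg \to P_v$ send $\eta$ to $\eta v$. If $F \in \fh$ and $Fv = \lambda v$, let $\beta_F\!: M_v \to P_v$ send $u \wedge v + st_v$ to $(F+\lambda)u$. It is well defined, since $u$ is unique modulo $v$ and
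\begin{equation} \label{nuEq}
\lr{(F+\lambda)u,v} = \nu(F)\lr{u,v}.
\end{equation}
\end{Not}

For $\xi \in \Sel(\fg)$ and $p \mid N$, conditions {\bf S4} and, where imposed, {\bf S5} become
\begin{equation} \label{AtP}
\xi(\tau_p) \in M_v \quad \text{and} \quad \pi_v\xi(\varphi_p) = \beta_{\theta(\varphi_p)} \, \xi(\tau_p).
\end{equation}

\begin{lem} \label{Dims}
If $\lr{v,v'} = 1$, then $\pi_v\!: M_{v'} \to P_v$ is bijective. If $\cL_\ell \subseteq \Hom(G_\ell,\fg)$ is the local condition defining $\Sel(\fg)$ at $\ell$, then
$$
\dim \cL_\infty = 2h, \qquad \dim \cL_2 \le \dim \fg + h, \qquad \dim \cL_p \le \dim \fg \, \text{ for } p \mid N.
$$
\end{lem}

\begin{proof}
An element of $M_{v'}$ can be written as $u \wedge v' + st_{v'}$ with $u \perp v$, and it sends $v$ to $u+sv'$. This vanishes only if $s = 0$ and $u = 0$. When $\fg = \fa_0$, we also have $u \perp v'$, so $u \ne v$. Thus the map is injective, and both sides have the same dimension. The bounds follow from this, \eqref{idem} and \eqref{AtP}.
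\end{proof}

\section{Linear algebra of the Weierstrass points} \label{Linear}

Let $\Omega = \{1,\dots,2g+1\}$. We take $E$ to be spanned by vectors $v_i$, $i \in \Omega$, with the single relation $\sum v_i = 0$ and with $\lr{v_i,v_j} = 1$ for $i \ne j$. An endomorphism having every $v_i$ as an eigenvector is a scalar. Put $v_{ij} = v_i+v_j$ and write $t_k$, $t_{ij}$, $M_k$, $P_k$, $\pi_k$ for the objects attached to $v_k$ and $v_{ij}$.

An endomorphism $y$ is determined by its {\em entries} $y_{ij} = \lr{yv_i,v_j}$ for $i \ne j$. By counting dimensions, $\fh$ corresponds to the set of all arrays for which $y_{ij}+y_{ji}$ is constant. The non-zero entries of $t_{ij}$ are at $(i,j)$ and $(j,i)$, so the $t_{ij}$ form a basis of $\fs$. The entry of $t_k$ at $(i,j)$ is 1 exactly when $k \ne i,j$. Hence the $t_k$ are independent and
\begin{equation} \label{tk}
\sum_k t_k = 1, \qquad t_k = 1 + \sum_{a \ne k} t_{ak}.
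\end{equation}
The $M_k$ span $\fg$. This is clear for $\fs$. The space $\fa_0$ consists of the sums of an even number of tensors $v_a \wedge v_b$, so it is spanned by the $v_{ab} \wedge v_k$ with $k \ne a,b$.

Fix a finite $\F_2$-vector space $\Gamma$, a linear surjection $\theta\!: \Gamma \to \fh$ and elements $\iota_k \in \Gamma$ with $\theta(\iota_k) = t_k$. Put $\iota = \sum \iota_k$ and
$$
\Gamma_k = \{ \gamma \in \Gamma \mid \theta(\gamma)v_k \in \F_2v_k \}.
$$
For $\gamma \in \Gamma_k$, write $\beta_{k,\gamma}\!: M_k \to P_k$ for $\beta_{\theta(\gamma)}$. Since $\theta(\iota) = 1$, we have $\iota \in \Gamma_k$ and $\beta_{k,\iota} = 0$. Since $t_jv_k = v_j$ for $j \ne k$, we have
\begin{equation} \label{Gen}
\Gamma = \Gamma_k + \textstyle{\sum_j} \, \F_2\iota_j \quad \text{and} \quad \Gamma/\Gamma_k \simeq E/\F_2v_k.
\end{equation}

\begin{lem} \label{Key}
Let $F \mapsto f_F$ be a linear map from $\fs$ to the $\F_2$-valued functions on two-element subsets of $\Omega$. Suppose that vectors $w_k \in E$ satisfy:
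\begin{enumerate}[{\rm a)}]
\item $f_F(a,k)+f_F(b,k) = \lr{(F+\lambda)w_k,v_{ab}}$ whenever $Fv_k = \lambda v_k$ and $a,b \ne k$; \vspace{2 pt}
\item $f_{t_k}(a,b) + \lr{w_k,v_{ab}}$ depends only on $k$, for distinct $a,b \ne k$.
\end{enumerate}
Then there is some $y \in \fh$ such that $w_k \equiv yv_k \pmod{v_k}$ for all $k$.
\end{lem}

\begin{proof}
Put $w_{ij} = \lr{w_i,v_j}$ and $z_{ij} = w_{ij}+w_{ji}$. By (a), $f_1$ is constant. Apply (a) to $F = t_{ak}$, which kills $v_i$ for $i \ne a,k$. We find that $f_F$ has one value $c_{ak}$ on all pairs disjoint from $\{a,k\}$ and that $f_F(a,i) = c_{ak}+w_{ia}+w_{ik}$. By \eqref{tk}, for $i,j \ne k$,
$$
f_{t_k}(i,j) = f_1 + \textstyle{\sum_{a \ne k}} \, c_{ak} + (w_{ij}+w_{ik}) + (w_{ji}+w_{jk}).
$$
By (b), $z_{ij}+z_{ik}+z_{jk}$ depends only on $k$. Being symmetric in $i,j,k$, it is a constant $\nu_0$. Then $z_{ij}+\nu_0$ sums to zero around every triangle, so it equals $r_i+r_j$ for suitable $r_i \in \F_2$. The array $y_{ij} = w_{ij}+r_i$ defines an element of $\fh$, and $yv_i = w_i+r_iv_i$.
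\end{proof}

\begin{prop} \label{Primal}
Let $\xi\!: \Gamma \to \fg$ be linear, with $\xi(\iota_k) \in M_k$ and $\pi_k\xi(\gamma) = \beta_{k,\gamma}\xi(\iota_k)$ for all $k$ and all $\gamma \in \Gamma_k$.
\begin{enumerate}[{\rm i)}]
\item If $\fg = \fs$, then $\xi = [y,\theta]$ for some $y \in \fh$. \vspace{2 pt}
\item If $\fg = \fa_0$, then $\xi+[y,\theta]$ has scalar values for some $y \in \fa$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a linear section $F \mapsto \hat{F}$ of $\theta$ with $\hat{t}_k = \iota_k$, and write $\xi(\iota_k) = w_k \wedge v_k + s_kt_k$. Lemma \ref{Key} applies to $f_F(a,b) = \lr{\xi(\hat{F})v_a,v_b}$, so we may take $w_k = yv_k$ with $y \in \fh$. Note that
$$
[y,t_k] = yv_k \wedge v_k + \nu(y)t_k, \quad \text{and} \quad [y,F]v_k = (F+\lambda)yv_k \, \text{ if } Fv_k = \lambda v_k.
$$

i) After subtracting $[y,\theta]$, we have $\xi(\iota_k) = s_k't_k$ and $\xi(\Gamma_k)v_k = 0$ for all $k$. Then $0 = \xi(\iota)v_j = \sum_{k \ne j} s_k'v_k$ for all $j$, so every $s_k'$ vanishes. By \eqref{Gen}, $\xi(\Gamma)$ kills every $v_k$.

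ii) Here $s_k = 0$. The map $\xi' = \xi+[y,\theta]+\nu(y)\theta$ kills every $\iota_k$, and $\xi'(\Gamma_k)v_k \subseteq \F_2v_k$. By \eqref{Gen}, its values are scalars. So $\nu(y)\theta$ takes values in $\fs$, which forces $\nu(y) = 0$. The function $\lr{yz,z}$ is then linear in $z$. It vanishes at each $v_k$, because $w_k \perp v_k$. Hence $y \in \fa$.
\end{proof}

We need a dual statement as well. The symplectic form identifies $P_k$ with its dual. Let $\cZ$ be the space of linear maps $\zeta\!: \Gamma \to \fg^*$ such that, for each $k$, there is some $w_k \in P_k$ with $\zeta(\iota_k)(\eta) = \lr{\pi_k\eta,w_k}$ for all $\eta \in \fg$. For $\gamma \in \Gamma_k$, define a pairing on $M_k \times \cZ$ by
\begin{equation} \label{Phi}
\Phi_{k,\gamma}(\eta,\zeta) = \zeta(\gamma)(\eta) + \lr{\beta_{k,\gamma}\eta,w_k} + \nu(\theta(\gamma)) \lr{\pi_k\eta,w_k}.
\end{equation}
Let $\cZ_0$ consist of the $\zeta$ such that $\Phi_{k,\gamma}(M_k,\zeta) = 0$ for all $k$ and all $\gamma \in \Gamma_k$.

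\begin{prop} \label{Dual}
We have $\dim \cZ_0 \le \dim \fg$ if $\fg = \fs$, and $\dim \cZ_0 \le \dim \fg+1$ if $\fg = \fa_0$.
\end{prop}

\begin{proof}
Let $\zeta \in \cZ_0$. If all $w_k$ vanish, then $\zeta(\Gamma)$ kills every $M_k$ by \eqref{Gen}, so $\zeta = 0$. It therefore suffices to count the families $(w_k)$. Put $f_F(a,b) = \zeta(\hat{F})(v_a \wedge v_b)$. When $\fg = \fa_0$, we first extend functionals to $\fa$ by a fixed projection $\fa \to \fa_0$. The equation $\Phi_{k,\hat{F}}(v_{ab} \wedge v_k,\zeta) = 0$ is condition (a) of Lemma \ref{Key}. Condition (b) holds because $(v_a \wedge v_b)v_k = v_{ab}$ and any two tensors $v_a \wedge v_b$ differ by an element of $\fa_0$. Thus $w_k \equiv yv_k \pmod{v_k}$ for some $y \in \fh$.

If $\fg = \fa_0$, then $\lr{yv_k,v_k} = 0$ for all $k$. Such a $y$ lies in $\fa$ as soon as it lies in $\fs$, so these $y$ form a space of dimension at most $\dim \fa+1$. Since $y = 1$ gives the zero family, $\dim \cZ_0 \le \dim \fa$.

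If $\fg = \fs$, write $w_k = yv_k+r_kv_k$. The pair $(y,r)$ lies in a space of dimension $\dim \fs+2g+2$. Taking $\gamma = \iota$ in \eqref{Phi} shows that $\zeta(\iota) = 0$. Evaluate this on $t_z$ and use \eqref{tk}, to obtain
$$
\lr{z,yz} + \lr{z,\textstyle{\sum} \, r_kv_k} = 0 \quad \text{for all } z \in E.
$$
As $(y,r)$ varies freely, the left side runs over all linear functions of $z$ and some non-linear ones. So at least $2g+1$ independent conditions are imposed. Finally, $y = 1$, $r = (1,\dots,1)$ is a solution giving the zero family.
\end{proof}

\begin{lem} \label{Forms}
There are at most two symmetric bilinear forms $b$ on $\fg$ such that $b(M_k,\ker \pi_k) = 0$ for all $k$.
\end{lem}

\begin{proof}
Let $\fg = \fs$. For $k \ne i,j$, we have $t_{ij} \in \ker \pi_k$, so $b(t_{ij},\cdot)$ kills $\sum_{k \ne i,j} M_k$. In the basis $\{v_k\}_{k \ne j}$, one sees that this sum is a hyperplane. It is the kernel of $\eta \mapsto \lr{\eta v_{ij},v_{ij}}$. Hence $b(t_{ij},t_{kl}) = c_{ij}\lr{v_{ij},v_{kl}}$ for some $c_{ij} \in \F_2$. Symmetry gives $c_{ij} = c_{ik}$, so all $c_{ij}$ are equal.

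Let $\fg = \fa_0$. Define $b_k$ on $v_k^\perp \times v_k^\perp$ by $b_k(u,\pi_k\eta) = b(u \wedge v_k,\eta)$. These forms determine $b$. If $j \ne k$ and $u,u'$ are orthogonal to $v_j$ and $v_k$, then
$$
b_k(u,u') = b(u \wedge v_k,u' \wedge v_j) = b_j(u',u).
$$
Let $u$ and $u'$ each be a sum of two of the $v_i$. As $|\Omega| \ge 7$, at least three indices are not involved, so $b_k(u,u')$ has the same value for all such indices $k$. The relations among the $v_{ij}$ are generated by triangles, and a triangle and a pair involve at most five indices. So these values define a bilinear form $\lr{y \, \cdot,\cdot}$ on $E$ which restricts to each $b_k$. From $b_k(v_k,v_k^\perp) = 0$, we get $yv_k \in \F_2v_k$ for all $k$, so $y$ is a scalar.
\end{proof}

For a subspace $U$ of $\fg$, put $U_{k,\gamma} = \{ \eta \in U \cap M_k \mid \beta_{k,\gamma}\eta \in \pi_kU \}$ and
$$
\kappa(U) = \sum_{k \in \Omega} \, \sum_{\gamma \in \Gamma_k} \left( \dim U_{k,\gamma} - \dim \pi_kU \right).
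$$

\begin{lem} \label{Subspaces}
If $U \ne \fg$ and some $U \cap M_k$ is non-zero, then $\kappa(U) < 0$.
\end{lem}

\begin{proof}
By Lemma \ref{Dims}, $\dim (U \cap M_k) \le \dim \pi_jU$ for $j \ne k$. All the $\Gamma_k$ have the same order. Pairing the indices by any cyclic permutation of $\Omega$, we find that $\kappa(U) \le 0$. Suppose that $\kappa(U) = 0$. Then all the spaces $U \cap M_k$ and $\pi_jU$ have one dimension $D \ge 1$, and $\beta_{k,\gamma}(U \cap M_k) \subseteq \pi_kU$ for all $k$ and $\gamma$.

If $U$ contains every $t_k$, then $\fg = \fs$ and $\pi_jU = E$, so $U$ contains every $M_k$. This is excluded. Hence some $U \cap M_k$ contains an element $u \wedge v_k+st_k$ with $u \notin \F_2v_k$. For $w \in v_k^\perp$ with $\lr{w,u} = 1$, the map $\beta_{t_w}$ sends this element to $w$. Such $w$ span $v_k^\perp$, so $\pi_kU$ contains the image of $v_k^\perp$. If $D = \dim P_k$, then $U$ again contains every $M_k$.

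The only case left is $\fg = \fs$ and $D = 2g-1$. The last argument now applies to every $k$ and gives $\pi_kU = v_k^\perp$. By \eqref{Gen}, there is some $\gamma \in \Gamma_k$ with $\nu(\theta(\gamma)) = 1$. Then \eqref{nuEq} shows that $u \perp v_k$ for all $u \wedge v_k+st_k$ in $U$. Comparing dimensions gives $t_k \in U$ for every $k$, which was excluded.
\end{proof}

\section{Arithmetic of split pencils} \label{Pencils}

The analytic input is the following consequence of \cite{GT1,GT2,GTZ}.

\begin{theo}[Green, Tao, Ziegler] \label{GTZ}
Let $\psi_1,\dots,\psi_s \in \Z[z_1,\dots,z_d]$ have degree $1$. Assume that their linear parts are pairwise non-proportional and are all positive at some point of $\R^d$, and that no prime divides all the values of $\prod \psi_i$. Then there are $\gg H^d(\log H)^{-s}$ points $z \in \Z^d$ with $|z| \le H$ at which every $\psi_i(z)$ is a positive prime.
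\end{theo}

A hypersurface contains only $O(H^{d-1})$ of these points. They are therefore Zariski dense, and we may require the primes to be distinct and to avoid a given finite set.

For a curve $Y^2 = \prod_{i \in \Omega} (X-b_i)$ with distinct $b_i \in \Q$, the classes $v_i = [(b_i,0)-\infty]$ identify the 2-torsion of the Jacobian with the space $E$ of \S \ref{Linear}. The Kummer cocycle of $v_i$ is $\theta(\cdot)v_i$. So the usual formula of 2-descent (\cite{Sf}; see also \cite[\S 2.1]{KM}) gives the entries of $\theta$:
\begin{equation} \label{Kummer}
\theta_{ij} = \chi_{b_i-b_j}.
\end{equation}

\begin{Def}
A {\em seed} is a family of distinct integers $(a_i)_{i \in \Omega}$ such that:
\begin{enumerate}[{\rm i)}]
\item the Jacobian $A_0$ of $Y^2 = \prod (X-a_i)$ has good reduction at all primes $\ell \le 2g+1$; \vspace{2 pt}
\item the part $N_0$ of $\prod_{i<j} |a_i-a_j|$ composed of primes greater than $2g+1$ is squarefree and has a prime factor in common with each $a_i-a_j$.
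\end{enumerate}
\end{Def}

\begin{lem} \label{Seeds}
Seeds are Zariski dense in affine $(2g+1)$-space.
\end{lem}

\begin{proof}
By Proposition \ref{GoodRed}, condition (i) holds on a residue class $a^0+M\Z^\Omega$, where the $a_i^0$ are distinct and $M$ is a high power of $\prod_{\ell \le 2g+1} \ell$. For $a = a^0+Mz$ and $i<j$, write $a_i-a_j = c_{ij}\psi_{ij}(z)$, with $c_{ij} = \gcd(a_i^0-a_j^0,M)$. The values of $\psi_{ij}$ are prime to $M$. Modulo a larger prime, the $a_i$ can be made distinct. Now apply Theorem \ref{GTZ} to the $\psi_{ij}$.
\end{proof}

Fix a seed from now on, and let $\theta_0$ be the homomorphism attached to $A_0$. Let $S_0$ consist of $\infty$, 2 and the primes dividing $N_0$. Let $K_0$ be generated by the square roots of $-1$, 2 and these primes, and put $\Gamma^0 = \Gal(K_0/\Q)$. Since $A_0$ has good reduction outside $N_0$, the map $\theta_0$ factors through $\Gamma^0$. If $p$ divides $N_0$ and $a_i-a_j$, then $\theta_0(\tau_p) = t_{ij}$. As $\nu(\theta_0(c)) = 1$, it follows that $\theta_0$ maps onto $\fh$.

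For integers $m$ and $n$, put $L_k = n-a_km$ and $L = \prod L_k$. Assume that $mL \ne 0$ and let $A$ be the Jacobian of
$$
C_{m,n}\!: \, Y^2 = (n-mX)\prod (X-a_i).
$$
With $L/(m(n-mX))$ as the new abscissa, this curve becomes $Y^2 = \prod (X-b_i)$, where
\begin{equation} \label{bij}
b_i = \frac{L}{mL_i} \quad \text{and} \quad b_i-b_j = (a_i-a_j)\prod_{k \ne i,j} L_k.
\end{equation}
By \eqref{Kummer}, $\theta = \theta_0 + \sum \chi_{L_k}t_k$. We therefore apply \S \ref{Linear} to
$$
\Gamma = \Gamma^0 \times \F_2^\Omega, \qquad \theta(\gamma_0,z) = \theta_0(\gamma_0) + \textstyle{\sum} \, z_kt_k,
$$
with $\iota_k$ the standard basis of $\F_2^\Omega$. These data do not depend on $(m,n)$, and the homomorphism $\theta$ of $A$ is obtained from the map $G \to \Gamma$ with $z_k = \chi_{L_k}$. A vector $yv_k$ is a multiple of $v_k$ exactly when $y_{kj}$ is independent of $j \ne k$. Hence
\begin{equation} \label{Gammak}
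\Gamma_k = \{ (\gamma_0,z) \mid z_j + \chi_{a_k-a_j}(\gamma_0) \text{ is independent of } j \ne k \}.
\end{equation}

Let $r$ be a positive even integer. The auxiliary primes will be indexed by a totally ordered set $I$ containing $r$ copies of each pair $(k,\gamma)$ with $k \in \Omega$ and $\gamma \in \Gamma_k$. Write $(k_\alpha,\gamma_\alpha)$ for the pair belonging to $\alpha \in I$. Put $o_{\alpha\alpha'} = \nu(\theta(\gamma_\alpha)) \, \nu(\theta(\gamma_{\alpha'}))$ if $\alpha < \alpha'$, and $o_{\alpha\alpha'} = 0$ otherwise.

\begin{prop} \label{Realize}
Let $\omega$ be an alternating $I \times I$ matrix over $\F_2$. There are primes $q_\alpha$, $\alpha \in I$, and $\gg H^2(\log H)^{-2g-1}$ pairs $(m,n)$ of size at most $H$, with the following properties.
\begin{enumerate}[{\rm i)}]
\item $L_k = p_k\prod_{k_\alpha = k} q_\alpha$, where the $p_k$ and $q_\alpha$ are distinct primes outside $S_0$. Each $L_k$ is a square in $\Q_\ell$ for all $\ell \in S_0$. \vspace{2 pt}
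\item $A$ has conductor $N = N_0L$ and satisfies the hypotheses of {\rm \S \ref{Selmer}}. The map $G \to \Gamma$ is onto and $\rho(G)$ is open in $\GSp_{2g}(\Z_2)$. \vspace{2 pt}
\item A Frobenius $\varphi_\alpha$ at $q_\alpha$ which fixes $\sqrt{q_\alpha}$ has image $\gamma_\alpha$ in $\Gamma$, and $\chi_{q_{\alpha'}}(\varphi_\alpha) = \omega_{\alpha\alpha'}+o_{\alpha\alpha'}$. \vspace{2 pt}
\item There is some $\delta \in \F_2$, depending on $(m,n)$, such that each $p_k$ has a Frobenius with image $\delta\iota$ in $\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
Use Dirichlet's theorem to choose, in order, distinct primes $q_\alpha > 2g+1$ outside $S_0$. Require that the Frobenius of $q_\alpha$ in $\Gamma^0$ be the first component of $\gamma_\alpha$ and that $\chi_{q_{\alpha'}}(\varphi_\alpha) = \omega_{\alpha\alpha'}$ for $\alpha' < \alpha$. Quadratic reciprocity gives the stated values for $\alpha' > \alpha$.

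Impose $m \equiv 0$ and $n \equiv 1$ modulo a high power of $N_0\prod_{\ell \le 2g+1} \ell$. Next, let $q = q_\alpha$, $k = k_\alpha$ and $\gamma_\alpha = (\gamma_0,z)$. Let $m$ be a unit modulo $q$ whose quadratic character is the constant in \eqref{Gammak}. Let $n \equiv a_km+qs \pmod{q^2}$, where $s$ is a unit of character $z_k$. Then $L_j \equiv (a_k-a_j)m \pmod{q}$ has character $z_j$ for $j \ne k$, and (iii) holds.

These conditions define a residue class of pairs $(m,n)$. On it, the quotients $L_k/\prod_{k_\alpha = k} q_\alpha$ are integral polynomials of degree 1 with values prime to the modulus. At any other prime, $(m,n) \equiv (0,1)$ makes them all units. Theorem \ref{GTZ} now gives (i) and the count.

By \eqref{bij} and Proposition \ref{GoodRed}, $A$ has good reduction at $\ell \le 2g+1$. The resultants of pairs of linear factors in the equation of $C_{m,n}$ are the $a_i-a_j$ and the $L_k$, up to sign. So for $\ell > 2g+1$, the reduction of the curve is smooth if $\ell \nmid N_0L$, and is otherwise irreducible with one node. This gives the conductor. For $p \mid N$, the value $\theta(\tau_p)$ is some $t_{ij}$ or $t_k$, and $\tau_{p_k}$ maps to $\iota_k$. The elements $\Theta(\tau_p) = \frac{1}{2}\log \rho(\tau_p)$ reduce to a spanning set of $\fs$. Hence the Lie algebra of $\rho(G)$ contains $\mathfrak{sp}_{2g}$. Since $\chi$ has infinite image, (ii) follows.

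Since $r$ is even and $L_k \equiv 1 \pmod{8N_0}$, the prime $p_k$ splits completely in $K_0$. Thus $a_k-a_j$ is a square modulo $p_k$. From $L_j \equiv (a_k-a_j)m \pmod{p_k}$, we find that the Legendre symbol $(L_j/p_k) = (-1)^{\delta_k}$ is independent of $j \ne k$. By (iii), and again because $r$ is even, it equals the Jacobi symbol $(L_j/L_k)$. But $(L_j/L_k) = (L_k/L_j)$, so all $\delta_k$ have a common value $\delta$. The $k$-th coordinate of Frobenius can be adjusted by $\tau_{p_k}$, and (iv) follows.
\end{proof}

\section{Rigid Jacobians} \label{Rigid}

We replace $\Sel(\fg)$ by a system of equations which depends on $\omega$ but not on $(m,n)$. For $\ell \in S_0$, Proposition \ref{Realize}(i) shows that $G_\ell \to \Gamma$ is the natural map to $\Gamma^0$. So the local condition $\cL_\ell$ and the restriction of any $\zeta \in \cZ$ to $G_\ell$ are independent of $(m,n)$. Let $( \, , \, )_\ell$ be the pairing between $\Hom(G_\ell,\fg)$ and $\Hom(G_\ell,\fg^*)$ given by the additive Hilbert symbol.

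\begin{Def}
A {\em tuple} consists of $\delta \in \F_2$ and elements
$$
\xi_\ell \in \cL_\ell \ \, (\ell \in S_0), \qquad D_k \in M_k \ \, (k \in \Omega), \qquad \eta_\alpha \in M_{k_\alpha} \ \, (\alpha \in I),
$$
with the $\eta_\alpha$ not all zero. It determines a linear map
$$
\xi^\flat = \chi_{-1}\xi_\infty(c) + \sum_{p \mid N_0} \chi_p \, \xi_p(\tau_p) + \sum_k z_kD_k \, : \, \Gamma \to \fg.
$$
The tuple is a {\em solution} for $\omega$ if, for all $\zeta \in \cZ$ and all $\alpha \in I$,
\begin{gather}
\sum_{\ell \in S_0} (\xi_\ell,\zeta)_\ell + \sum_k \Phi_{k,\delta\iota}(D_k,\zeta) + \sum_{\alpha'} \Phi_{k_{\alpha'},\gamma_{\alpha'}}(D_{k_{\alpha'}}+\eta_{\alpha'},\zeta) = 0, \label{Recip} \\
\pi_{k_\alpha}\Big( \xi^\flat(\gamma_\alpha) + \sum_{\alpha'} (\omega_{\alpha\alpha'}+o_{\alpha\alpha'})\eta_{\alpha'} \Big) = \beta_{k_\alpha,\gamma_\alpha}(D_{k_\alpha}+\eta_\alpha). \label{AtQ}
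\end{gather}
Let $n_\fg(\omega)$ be the number of solutions.
\end{Def}

Note that \eqref{Recip} does not involve $\omega$.

\begin{lem} \label{Model}
If $n_\fg(\omega) < 2^{\dim \fg}$, then $\Sel(\fg) = \Inn(\fg)$ for every $A$ attached to $\omega$ by {\rm Proposition \ref{Realize}}.
\end{lem}

\begin{proof}
Let $\xi \in \Sel(\fg)$. Put $\xi_\ell = \xi|_{G_\ell}$, $D_k = \xi(\tau_{p_k})$ and $\eta_\alpha = \xi(\tau_{q_\alpha})+D_{k_\alpha}$, and take $\delta$ from Proposition \ref{Realize}(iv). By \eqref{expand}, $\xi = \xi^\flat + \sum \chi_{q_\alpha}\eta_\alpha$, so these data determine $\xi$. Equation \eqref{AtQ} is condition \eqref{AtP} at $q_\alpha$. At an odd prime $p$, the tame symbol is
$$
(\xi,\zeta)_p = \zeta(\varphi_p)(\xi(\tau_p)) + \zeta(\tau_p)(\xi(\varphi_p)) + \chi_{-1}(\varphi_p) \, \zeta(\tau_p)(\xi(\tau_p)).
$$
If $p \mid L_k$ and $\varphi_p$ maps to $\gamma$, this equals $\Phi_{k,\gamma}(\xi(\tau_p),\zeta)$ by \eqref{AtP}. The symbol vanishes for $p \nmid 2N$. Hence \eqref{Recip} is Hilbert's reciprocity law.

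The centralizer of $\fh$ consists of the scalars, so $\dim \Inn(\fg) = \dim \fg$. Inner classes factor through $\Gamma$, so adding one to $\xi$ does not change the $\eta_\alpha$. If some $\eta_\alpha$ were non-zero, we would thus have $2^{\dim \fg}$ solutions. Hence $\xi = \xi^\flat$, and \eqref{AtQ} shows that Proposition \ref{Primal} applies. After subtracting an inner class, $\xi$ has scalar values, so it vanishes by the remark following \eqref{expand}.
\end{proof}

\begin{prop} \label{Moment}
As $r \to \infty$, the average of $n_\fg(\omega)$ over all alternating matrices $\omega$ is at most $4 \cdot 2^{\dim \cZ_0 - \Delta(\fg)} + o(1)$.
\end{prop}

\begin{proof}
Implied constants are independent of $r$. Abbreviate $M_\alpha = M_{k_\alpha}$, and likewise $P_\alpha$ and $\pi_\alpha$. Recall that $|M_\alpha| = |P_\alpha|$. There are $O(1)$ choices for the {\em head} $(\delta,(\xi_\ell),(D_k))$ of a tuple.

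Fix a tuple and let $U \ne 0$ be the span of its $\eta_\alpha$. The equations \eqref{AtQ} prescribe the value at $\omega$ of the linear map
$$
\Lambda\!: \, \omega \mapsto \Big( \pi_\alpha \sum_{\alpha'} \omega_{\alpha\alpha'}\eta_{\alpha'} \Big)_\alpha \in \bigoplus_\alpha \pi_\alpha U.
$$
So they hold with probability at most $1/|{\rm Im} \, \Lambda|$. The annihilator of ${\rm Im} \, \Lambda$ consists of the families of functionals $f_\alpha$ on $U$, with $f_\alpha$ factoring through $\pi_\alpha$, such that $f_\alpha(\eta_{\alpha'}) = f_{\alpha'}(\eta_\alpha)$ for all $\alpha,\alpha'$. This symmetric matrix defines a form on $\F_2^I$ which factors through $\F_2^I \to U$ in one variable, hence in both. Thus
\begin{equation} \label{Ann}
f_\alpha = b(\eta_\alpha,\cdot) \quad \text{for a symmetric bilinear form } b \text{ on } U.
\end{equation}
In particular, the probability is $O(\prod_\alpha |\pi_\alpha U|^{-1})$. We divide the tuples into three classes.

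\vspace{3 pt}
\noindent {\bf Case 1}. $U \ne \fg$. Fix $U$ and the head. Equation \eqref{AtQ} can hold only if $\beta_{k_\alpha,\gamma_\alpha}\eta_\alpha$ lies in a coset of $\pi_\alpha U$ determined by the head. This leaves at most $|U_{k_\alpha,\gamma_\alpha}|$ choices for $\eta_\alpha$. The contribution to the average is $O(2^{r\kappa(U)})$, which tends to 0 by Lemma \ref{Subspaces}.

\vspace{3 pt}
\noindent {\bf Case 2}. $U = \fg$, but for some $k$, the $\eta_\alpha$ with $k_\alpha = k$ omit an element of $M_k$. There are $o(\prod_\alpha |M_\alpha|)$ such tuples, and each is a solution with probability $O(\prod_\alpha |P_\alpha|^{-1})$. Their contribution is $o(1)$.

\vspace{3 pt}
\noindent {\bf Case 3}. For every $k$, the $\eta_\alpha$ with $k_\alpha = k$ exhaust $M_k$. Then $U = \fg$, and the form in \eqref{Ann} satisfies $b(M_k,\ker \pi_k) = 0$. By Lemma \ref{Forms}, the equations \eqref{AtQ} hold with probability at most $2\prod_\alpha |P_\alpha|^{-1}$.

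It remains to count the tuples satisfying \eqref{Recip}. For a fixed head, this is a system of affine equations in $(\eta_\alpha)$. Its rank is $\dim \cZ - \dim \cZ_0$, since every pair $(k,\gamma)$ occurs in $I$. As $\dim \Gamma^0 = |S_0|$, we have
$$
\dim \cZ = |S_0|\dim \fg + \textstyle{\sum_k} \dim P_k.
$$
By Lemma \ref{Dims},
$$
\textstyle{\sum_{\ell \in S_0}} \dim \cL_\ell + \textstyle{\sum_k} \dim M_k \le (|S_0|-1)\dim \fg + 3h + \textstyle{\sum_k} \dim P_k = \dim \cZ - \Delta(\fg).
$$
Allowing for both values of $\delta$, at most $2 \cdot 2^{\dim \cZ_0-\Delta(\fg)}\prod_\alpha |M_\alpha|$ tuples satisfy \eqref{Recip}. Multiplying by the probability gives the main term.
\end{proof}

\begin{theo} \label{PencilThm}
For every seed, there are $\gg H^2(\log H)^{-2g-1}$ coprime pairs $(m,n)$ of size at most $H$ such that the Jacobian of $C_{m,n}$ is rigid and has open $2$-adic image.
\end{theo}

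\begin{proof}
Combine Propositions \ref{Moment} and \ref{Dual} with \eqref{surplus}. The proportion of $\omega$ for which $n_\fg(\omega) \ge 2^{\dim \fg}$ is at most $\frac{1}{2}+o(1)$ when $\fg = \fs$, and at most $\frac{1}{4}+o(1)$ when $\fg = \fa_0$. For large even $r$, some $\omega$ avoids both events. The Jacobians attached to it by Proposition \ref{Realize} are rigid, by Lemma \ref{Model} and Criterion \ref{Crit}. The pairs are coprime because the $L_k$ are.
\end{proof}

\begin{proof}[Proof of Theorem {\rm \ref{MainThm}}]
The map sending $(a,t)$ to the double cover branched at $t$ and the $a_i$ dominates the moduli space. Seeds $a$ are Zariski dense by Lemma \ref{Seeds}, and Theorem \ref{PencilThm} supplies infinitely many $t = n/m$ for each of them. This proves density. For a fixed seed and a fixed $\omega$, pairs of size at most $H$ give conductors $N_0L = O(H^{2g+1})$. The conductor determines the set of the $p_k$, so it arises from at most $(2g+1)!$ pairs. The count follows.
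\end{proof}

\begin{proof}[Proof of Corollary {\rm \ref{MainCor}}]
By the K\"{u}nneth formula, $H^2(Y_{\ov{\Q}},\Q_2(1))$ is a sum of direct summands of $\End V$. For the rest, let $W$ be $\Sym^2V(-1)$ or $\wedge^2V(-1)$. It is self-dual and $H^1_f(\Q,W) = 0$. Global duality \cite[II.2.2]{FP} gives
$$
\dim H^1_f(\Q,W(1)) = \dim W^{c=1} - \dim D_{\rm dR}(W)/{\rm Fil}^0 - \dim W^G.
$$
The terms on the right are $g^2$, $\frac{1}{2}g(g+1)$, 0 in the first case and $g^2$, $\frac{1}{2}g(g-1)$, 1 in the second.
\end{proof}

\appendix

\section{Good reduction at small primes} \label{Small}

When $\ell$ is small, the $2g+2$ rational branch points cannot stay distinct modulo $\ell$. The Jacobian may still have good reduction, because the curve can degenerate to a chain of elliptic curves.

\begin{prop} \label{GoodRed}
For any prime $\ell$ and any $g \ge 1$, consider the families of $2g+1$ distinct $a_i \in \Z_\ell$ such that the Jacobian of $Y^2 = \prod (X-a_i)$ has good reduction. They form a non-empty open set.
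\end{prop}

\begin{proof}
Let $\cA$ be a principally polarized abelian scheme over a $\Q_\ell$-variety $S$, and suppose that $\cA_s$ has good reduction for some $s \in S(\Q_\ell)$. Take $n \ge 3$ prime to $\ell$, so that $K = \Q_\ell(\cA_s[n])$ is unramified. The scheme of level $n$ structures is \'{e}tale over $S$. A neighborhood of $s$ therefore maps continuously to the $K$-points of the fine moduli scheme $\cA_{g,n}$ over $\Z_\ell$. The integral points are open among these, and good reduction descends along unramified extensions. So good reduction is an open condition on $S(\Q_\ell)$.

For existence, use induction on $g$. Put $\beta = -1$ if $\ell$ is odd and $\beta = 16$ if $\ell = 2$. The curve $C_1\!: Y^2 = X(X+1)(X+\beta)$ has good reduction. Indeed, for $\ell = 2$ it has the model $Y^2+XY = X^3+4X^2+X$, of discriminant 225. Given a suitable curve $C'\!: Y^2 = \prod (X-a_i')$ of genus $g-1$, consider
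$$
Y^2 = (X+1)(X+\beta)\prod (X-\beta s^2a_i')
$$
as a double cover of the conic $XW = s^2$. At $s = 0$, three branch points lie on one component of the conic and $2g-1$ on the other. Both numbers are odd, so the normalized cover is a stable curve near $s = 0$ whose central fiber has two components meeting in one point. The coordinates $X$ and $X/(\beta s^2)$ identify these components with $C_1$ and $C'$. The Jacobians therefore form an abelian scheme near $s = 0$, with central fiber $C_1 \times {\rm Jac}(C')$. By openness, any sufficiently small $s \ne 0$ will do.
\end{proof}

\end{document}
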